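# The Eyring–Kramers law without a Gibbs measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $1+O(h^\infty)$, the rate at which a small-noise diffusion passes from one stable equilibrium to another through saddle points. We assume no knowledge of the invariant measure, no symmetry, and no smoothness of the quasipotential. The noise may be degenerate. We deduce sharp asymptotics for mean transition times and exponentially small eigenvalues. This proves the formula predicted by Bouchet and Reygner, and gives a formula that remains valid where theirs is undefined. The results cover Kramers–Fokker–Planck operators with non-conservative forces and chains of oscillators between heat baths at different temperatures.

## 1. Introduction

Consider on $\mathbb R^n$, as $h\to0$, the diffusion and generator
$$dX=b(X)\,dt+\sqrt{2h}\,\sigma(X)\,dw,\qquad L=b\cdot\nabla+h\,a:\nabla^2,\qquad a=\sigma\sigma^T .$$

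### 1.1 Previous results

For reversible diffusions, the Eyring–Kramers law for transition times and small eigenvalues was proved in [BEGK, BGK, HKN]. Hérau, Hitrik and Sjöstrand [HHS1] obtained complete eigenvalue expansions for Kramers–Fokker–Planck operators, using supersymmetry and a PT symmetry. Bony, Le Peutrec and Michel [BLM] removed both symmetries. Other non-reversible and hypoelliptic results are in [LMS, LM, LS, LRS, WZ]. All these works assume an explicit Gibbs stationary state.

Out of equilibrium there is usually no such state. For a chain of oscillators between two different temperatures, [HHS2] shows that a smooth supersymmetric structure can fail to exist. Freidlin–Wentzell theory [FW] gives only logarithmic asymptotics. Le Peutrec, Michel and Nectoux [LMN] obtained a sharp non-Gibbsian exit time for elliptic processes. They assume a smooth orthogonal decomposition of $b$ and a non-characteristic boundary, so no saddle of $b$ is crossed.

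For transitions through a saddle, Maier and Stein [MS] derived a prefactor formally in dimension two. Bouchet and Reygner [BR] did so in all dimensions, assuming a smooth quasipotential with nondegenerate Hessian at the saddle. To my knowledge, no general proof was known.

### 1.2 Setting

A *path* is a solution of $\dot x=b(x)+\sigma(x)v$ together with its control $v\in L^2$. Its *cost* is $I=\frac14\int|v|^2dt$. Its adjoint equation is
$$\dot p=-\partial_x\big[p\cdot(b(x)+\sigma(x)v)\big].\tag{1}$$
We assume throughout:

**(A1)** $b$ and $\sigma$ are smooth. The matrix $\sigma$ and all derivatives of $b,\sigma$ of positive order are bounded. There is a smooth proper function $\Psi\ge1$ with bounded Hessian and $b\cdot\nabla\Psi\le C-c\Psi$.

**(A2)** The flow of $b$ has finitely many compact minimal sets.

**(A3)** Along any path, on any time interval, the only solution of (1) with $\sigma(x)^Tp\equiv0$ is $p=0$.

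Condition (A3) says that the map from controls to endpoints is a submersion. It is automatic when $a>0$, and it holds for the kinetic models of Section 9.

A *sink* is a linearly stable equilibrium. Let $d(x,y)$ be the infimum of the costs of paths from $x$ to $y$, of any duration. For distinct sinks $m,m'$ put
$$V=d(m,\cdot),\qquad W=d(\cdot,m'),\qquad S=d(m,m').$$
Then $V+W\ge S$. Set
$$\mathcal K=\{V+W=S\},\qquad \mathcal K^\circ=\mathcal K\cap\{0<V<S\}.$$

The pair $(m,m')$ is **direct** if $S<\infty$ and every minimal set in $\mathcal K$ other than $m,m'$ is a *gate*. A gate is a hyperbolic equilibrium in $\mathcal K$ with a one-dimensional unstable manifold, one branch of which converges to $m'$ and the other to a different sink.

The system is **bistable** if its only minimal sets are two sinks and a hyperbolic saddle whose one-dimensional unstable manifold joins them. In that case $(m,m')$ is direct as soon as $S<\infty$.

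### 1.3 Results

**Theorem 1 (the rate).** *Let $(m,m')$ be direct.*

*(a) $V$ is smooth near $m$, and $V,W$ are smooth near $\mathcal K^\circ$. The set $\mathcal K^\circ$ is a nonempty union of orbits of $b+2a\nabla V$ running from $m$ to a gate. We call them instantons.*

*(b) Let $\tau$ be the hitting time of a compact neighbourhood $\mathcal T$ of $m'$ contained in its basin. There is $\varepsilon_0>0$ such that for each $\varepsilon\in(0,\varepsilon_0)$, uniformly for $e^{\varepsilon/h}\le t\le e^{\varepsilon_0/h}$,*
$$\mathbb P_m(\tau\le t)=t\,k(h)\,(1+O(h^\infty)),$$
$$k(h)=\frac{(2\pi h)^{(1-n)/2}}{2\pi}\int_\Sigma\beta(x;h)\,e^{-(V+W)(x)/h}\,d\Sigma .\tag{2}$$
*Here $\Sigma$ is a small ellipsoid around $m$. The amplitude $\beta\sim\sum h^j\beta_j$ is given by transport equations and is supported near $\mathcal K\cap\Sigma$, where $\beta_0>0$. Up to a factor $1+O(h^\infty)$, $k$ does not depend on $\mathcal T$.*

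*(c) Always $c\le k(h)e^{S/h}\le Ch^{(1-n)/2}$. If $b,\sigma$ are analytic near $\mathcal K$, then $k(h)\sim c\,h^{-\alpha}|\log h|^je^{-S/h}$ for some $c>0$, some rational $\alpha\ge0$ and some integer $j\ge0$.*

Theorem 1 allows infinitely many instantons, and degenerate ones. Call an instanton *nondegenerate* if $\nabla^2(V+W)$ has rank $n-1$ along it.

At a gate $s$, let $\lambda>0$ be the unstable eigenvalue. Choose $\xi$ with $Db(s)^T\xi=\lambda\xi$ and $\xi\cdot a(s)\xi=\lambda$. Put
$$M_m=Db(m),\qquad M_s=Db(s)-2a(s)\xi\xi^T .$$
For $e\in\{m,s\}$, let $Q_e>0$ solve $M_eQ_e+Q_eM_e^T+2a(e)=0$. Finally put
$$F=\operatorname{div}b+a:\nabla^2V+2\sum_{i,j}\partial_ia_{ij}\,\partial_jV .$$

**Theorem 2 (the prefactor).** *Let $(m,m')$ be direct.*

*(a) If all instantons are nondegenerate, they are finite in number and*
$$k(h)\sim e^{-S/h}(c_0+c_1h+c_2h^2+\cdots),\qquad c_0=\sum_\gamma c_\gamma ,$$
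$$c_\gamma=\frac1{2\pi}\sqrt{\frac{\lambda\det Q_s}{\det Q_m}}\ \lim_{t\to+\infty}\left(\frac{\dot\gamma\cdot Q_s^{-1}\dot\gamma}{\dot\gamma\cdot\nabla V(\gamma)}\right)^{1/2}\exp\Big(-\int_{-\infty}^tF(\gamma)\Big).\tag{3}$$
*Here $s=\gamma(+\infty)$, and the limit exists in $(0,\infty)$.*

*(b) Suppose that $\nabla^2V(\gamma(t))$ converges to an invertible matrix $H_*$ as $t\to+\infty$. Then $\gamma$ is nondegenerate and (3) is the Bouchet–Reygner constant*
$$c_\gamma=\frac\lambda{2\pi}\sqrt{\frac{\det\nabla^2V(m)}{|\det H_*|}}\ \exp\Big(-\int_{-\infty}^{\infty}F(\gamma)\Big).\tag{4}$$

*(c) Let $\gamma$ be nondegenerate. The hypothesis of (b) holds if all stable eigenvalues of $Db(s)$ have real part less than $-\lambda$. If instead $\gamma$ arrives tangentially to the stable manifold of $s$, then $\det\nabla^2V(\gamma(t))\to0$ and $\int^tF(\gamma)\to+\infty$, so (4) reads $0/0$.*

Tangential arrival was observed in [MS]. Section 8 shows that it occurs for an open set of systems, so (3) is needed.

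Now let $m_1,\dots,m_N$, $N\ge2$, be sinks. Write $S_{ij}=d(m_i,m_j)$, and write $k_{ij}$ for the rate (2) of a direct pair. Let $P_t=e^{tL}$ act on the continuous functions with $f/\Psi\to0$ at infinity, with norm $\sup|f|/\Psi$.

A *forest* is a set of arrows $i\to j$ on $\{1,\dots,N\}$ with no cycle and at most one arrow leaving each vertex. Let $E_r$ be the minimum of $\sum S_{ij}$ over forests with $r$ arrows.

**Theorem 3 (transition times and eigenvalues).** *Assume that the union of the basins of the $m_j$ is dense and that all $S_{ij}$ are finite.*

*(a) Fix $i$. Suppose that the pairs minimizing $S_{ij}$ over $j\ne i$ are direct, and let $\kappa$ be the sum of their rates. Let $\tau$ be the hitting time of the union of small closed balls $\mathcal T_j$ around the $m_j$, $j\neq i$. Then*
$$\mathbb E_{m_i}\tau=\kappa^{-1}(1+O(h^\infty)),\qquad \sup_{t\ge0}\big|\mathbb P_{m_i}(\tau>t)-e^{-\kappa t}\big|=O(h^\infty).$$

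*(b) There are $t_1=e^{o(1/h)}$ and a rank $N$ projection $\Pi$ commuting with $P_t$ such that $\|P_t(1-\Pi)\|\le Ce^{-t/t_1}$. In a suitable basis of its range, $L$ has a real matrix $K$ with zero row sums. For $i\neq j$ we have $|K_{ij}|\le e^{-(S_{ij}-o(1))/h}$, and $K_{ij}=k_{ij}(1+O(h^\infty))$ for direct pairs.*

*(c) Suppose that all arrows of minimizing forests are direct and that $E_r-E_{r-1}$ is strictly increasing. Let $f_r$ be the sum of $\prod k_{ij}$ over the minimizing forests with $r$ arrows, with $f_0=1$. Then the $N$ small eigenvalues of $-L$ are real and simple. They are $0$ and*
$$(f_r/f_{r-1})(1+O(h^\infty)),\qquad 1\le r\le N-1 .$$

In a bistable system, an orbit that accumulates at the saddle without converging to it also accumulates on an unstable branch, and so converges to a sink. Hence the basins have dense union. **For every bistable system with $S_{12},S_{21}<\infty$, the mean transition times are therefore $1/k_{12}$ and $1/k_{21}$, and the spectral gap is $k_{12}+k_{21}$, up to factors $1+O(h^\infty)$.**

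**Theorem 4 (genericity).** *Among bistable systems with $S<\infty$, having exactly one instanton, which is nondegenerate, is a dense and open property in the following sense.*

*(a) It can be achieved by an arbitrarily $C^\infty$-small, compactly supported change of $b$ with values in the range of $\sigma$.*

*(b) Suppose it holds for $(b,\sigma)$. Let $(b_\epsilon,\sigma_\epsilon)\to(b,\sigma)$ in $C^\infty_{\rm loc}$ be bistable systems satisfying (A3), and (A1) with the same $\Psi$ and constants. Then it holds for small $\epsilon$.*

Transitions through periodic orbits or non-hyperbolic saddles are not treated.

### 1.4 Method

We never approximate the stationary density near a saddle, where $V$ may be singular. Instead we build an approximate solution of $Lu=0$ along all of $\mathcal K\setminus\{m\}$ and cut it off near $m$. Dynkin's formula then needs precise information on the law of $X$ only near $m$, where the drift is contracting.

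The error-function form of $u$ at a saddle goes back to Kramers, and its all-order version is from [BLM]. Formula (2) is analogous to the Helffer–Sjöstrand interaction formula [HS]. For elliptic diffusions, the regularity of $V$ and the density near $m$ were studied in [DD, Da]. The use of forests is due to Wentzell; see [FW, Ch. 6].

## 2. Geometry of optimal paths

We use three standard facts.

- On a bounded time interval, a path depends smoothly on $(x(0),v)\in\mathbb R^n\times L^2$.
- Paths converge locally uniformly when their initial points converge and their controls converge weakly.
- The limit set of a bounded half-infinite path of finite cost is invariant under the flow of $b$, so it contains a minimal set.

Let $H(x,p)=b\cdot p+p\cdot ap$. For smooth $f$, along any path,
$$\tfrac14|v|^2=\tfrac d{dt}f(x)+\tfrac14|v-2\sigma^T\nabla f|^2-H(x,\nabla f).\tag{5}$$

**Lemma 1.** *The functions $V,W:\mathbb R^n\to[0,\infty]$ are continuous, and the sublevel sets of $V$ are compact. If $W(x)<\infty$, there is a path on $[0,\infty)$ from $x$ along which $W$ decreases exactly by the cost. If $V(x)<\infty$, there is a path on $(-\infty,0]$ ending at $x$ along which $V$ increases exactly by the cost.*

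We call these paths *forward optimal* and *backward optimal*.

*Proof.* By (A3) and the implicit function theorem, both endpoints of a path can be moved slightly with a slight change of cost. This gives upper semicontinuity.

Let $x_k\to x$ and $W(x_k)\to w<\infty$. Take almost minimizing paths from $x_k$ to $m'$, prolonged by resting at $m'$. A subsequence converges to a path from $x$. Move the position of the limit at time $1$ to that of the $k$-th path, and then follow the latter. This gives $W(x)\le w$. Taking $x_k=x$, the limit path is forward optimal. For $V$, reverse time.

Since $|\nabla\Psi|^2\le C\Psi$, along paths $\dot\Psi\le C-\frac c2\Psi+C|v|^2$. Hence $\Psi\le C(1+V)$. ∎

The increments of $V$ and of $-W$ never exceed the cost. By (5), wherever these functions are smooth, $H(x,\nabla V)=0$ and $H(x,-\nabla W)=0$. There, backward and forward optimal paths follow respectively
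$$Y=b+2a\nabla V,\qquad Z=b-2a\nabla W .$$
Let $\mathcal B$ be the basin of $m'$. Then $W=0$ on $\overline{\mathcal B}$.

**Lemma 2.** *(a) $V>0$ away from $m$, $V$ is smooth near $m$, and $\nabla^2V(m)=Q_m^{-1}$. The point $m$ is a sink of $-Y$.*

*(b) Each gate $s$ has arbitrarily small open neighbourhoods $\mathcal U_s$ carrying a smooth function $\ell_0$ with $\nabla\ell_0(s)=\pm\xi$ and*
$$b\cdot\nabla\ell_0=q\,\ell_0,\qquad q:=\nabla\ell_0\cdot a\nabla\ell_0\ge\lambda/2 .$$
*The set $\{\ell_0=0\}$ is the local stable manifold, $\{\ell_0>0\}\subset\mathcal B$, and $W=\ell_0^2/2$ on $\{\ell_0\le0\}$. The field $Z_0=b-2\ell_0a\nabla\ell_0$ has a sink at $s$ with linearization $M_s$. Its forward flow preserves $\mathcal U_s$ and contracts it to $s$.*

*Proof.* At $(e,0)$, with $e$ an equilibrium, the linearized Hamilton equations are $\dot x=Db\,x+2ap$ and $\dot p=-Db^Tp$. If $e$ is hyperbolic, the stable and unstable manifolds of $(e,0)$ are Lagrangian and lie in $\{H=0\}$.

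(a) By (A3) for the constant path, $Q_m=2\int_0^\infty e^{tM_m}ae^{tM_m^T}dt$ is positive definite. The unstable space is $\{x=Q_mp\}$. So the local unstable manifold is the graph of $\nabla V_0$, with $V_0(m)=0$ and $\nabla^2V_0(m)=Q_m^{-1}$.

By (5), a path from $m$ to $x$ costs at least $V_0(x)$ if it stays in the small set $\{V_0<r_0\}$, and at least $r_0$ otherwise. The orbits of $b+2a\nabla V_0$ give equality. Thus $V=V_0$ on this set and $V\ge r_0$ outside it.

(b) By (A3), $\sigma(s)^T$ does not annihilate the eigenvector $\xi$, so $\xi$ can be normalized as stated. The space $\{p=-\xi\xi^Tx\}$ is invariant, with dynamics $\dot x=M_sx$. The matrix $M_s$ agrees with $Db(s)$ on the stable space $\xi^\perp$, and $\xi^TM_s=-\lambda\xi^T$. So $M_s$ is stable. If $\sigma^Te^{tM_s^T}p\equiv0$, then $e^{tM_s^T}p=e^{tDb(s)^T}p$, and (A3) gives $p=0$. Hence $Q_s>0$.

The local stable manifold of $(s,0)$ is therefore the graph of $-\nabla W_0$, with $W_0(s)=0$ and $\nabla^2W_0(s)=\xi\xi^T$. It contains the stable manifold of $b$ inside $\{p=0\}$. So $W_0$ vanishes to second order on that hypersurface, and $W_0=\ell_0^2/2$ with $\ell_0$ smooth. The equation $H(x,-\nabla W_0)=0$ becomes $b\cdot\nabla\ell_0=q\ell_0$. Choose the sign so that $\ell_0>0$ on the branch converging to $m'$.

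Fix a small closed ball around $s$. We use the following observation. If paths have initial points tending to $s$ and costs tending to zero, their first exit points from the ball accumulate only on the local unstable manifold. Indeed, the exit times tend to infinity, so the backward orbit of any limit point stays in the ball.

Orbits of $b$ with $\ell_0>0$ leave the ball with $\ell_0>0$. By the observation, those starting near $s$ lie in the open set $\mathcal B$.

Now let $\ell_0(x)<0$. The $Z_0$-orbit of $x$ gives $W(x)\le W_0(x)$. Consider a forward optimal path from $x$. If it reaches $\{\ell_0=0\}$ inside the ball, (5) gives $W(x)\ge W_0(x)$. The same holds if it stays in the ball forever, since it then converges to $s$.

Otherwise it exits with $\ell_0<0$. If this happened for a sequence $x\to s$, then $W$ would vanish at a point of the other branch, and hence at the sink to which that branch converges. This contradicts (a) for that sink. Finally, take for $\mathcal U_s$ a small sublevel set of a quadratic Lyapunov function of $Z_0$. ∎

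**Lemma 3.** *Theorem 1(a) holds. Moreover, $\mathcal K\cap\{W=0\}$ consists of $m'$, the gates, and their branches converging to $m'$.*

*Proof. Step 1: Hamiltonian lifts.* For $0<r<S$, almost minimizing paths from $m$ to $m'$ cross the compact set $\{V=r\}$. Hence $\mathcal K^\circ\neq\emptyset$.

For $x\in\mathcal K$, concatenate a backward and a forward optimal path to get $\gamma:\mathbb R\to\mathbb R^n$ with $\gamma(0)=x$. Since $V+W\ge S$, the path stays in $\mathcal K$, and on every segment the increments of $V$ and $-W$ both equal the cost. So every segment minimizes the cost between its endpoints.

By (A3) and Lagrange multipliers, $v=2\sigma^Tp$ for a unique solution $p$ of (1). Thus $(\gamma,p)$ is a Hamiltonian orbit of $H$. Either half of $\gamma$ determines this orbit, so both optimal paths are unique. Also, if $v$ vanishes on an interval, then $p\equiv0$.

*Step 2: limits.* Let $x\in\mathcal K^\circ$. Then $p\not\equiv0$, so $W>0$ along $\gamma$, and $\gamma$ never enters $\mathcal B$. Its forward limit set contains a minimal set, which is neither $m$ nor $m'$, and so is a gate $s$. Thus $\gamma$ enters $\mathcal U_s\cap\{\ell_0<0\}$, follows $Z_0$, and converges to $s$. Its backward limit set contains a minimal set on which $W>0$, which must be $m$. By Lemma 2(a), $\gamma(-\infty)=m$.

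If $x\in\mathcal K$ and $W(x)=0$, then $p\equiv0$, and $\gamma$ is an orbit of $b$ in $\mathcal K\cap\{W=0\}$. In negative time it accumulates at $m'$ or at a gate. By Lemma 2(b), either $x\in\mathcal B$ or $x$ is that gate. If $x\in\mathcal B\setminus\{m'\}$, its backward limit set is connected and disjoint from $\mathcal B$, so it is a single gate. This proves the last assertion, the converse inclusion being clear.

*Step 3: no conjugate points.* Let $x\in\mathcal K^\circ$, and choose $T>0$ with $\gamma(T)\in\mathcal U_s$. For $z$ near $\gamma(T)$, let $\pi(z)$ be the position at time $0$ of the Hamiltonian orbit passing through $(z,-\nabla W(z))$ at time $T$. We claim that $D\pi(\gamma(T))$ is invertible.

For paths $x_v$ on $[-1,T]$ starting at $\gamma(-1)$, let $\mathcal J(v)=I(v)+W(x_v(T))$. The control of $\gamma$ minimizes $\mathcal J$, so $\mathcal J''\ge0$ there. Also
$$\nabla \mathcal J(v)=\tfrac12v-\sigma(x_v)^Tp_v ,$$
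where $p_v$ solves (1) with $p_v(T)=-\nabla W(x_v(T))$.

A nonzero vector in $\ker D\pi$ gives a nonzero solution $(\delta x,\delta p)$ of the linearized Hamilton equations on $[0,T]$, with $\delta x(0)=0$ and $\delta p(T)=-\nabla^2W\,\delta x(T)$. Put $\delta v=2\delta(\sigma^Tp)$ on $[0,T]$ and $\delta v=0$ on $[-1,0]$.

On $[0,T]$, the variation of $(x_v,p_v)$ in the direction $\delta v$ is $(\delta x,\delta p)$. Hence $\mathcal J''\delta v=0$ on $[0,T]$, and so $\langle \mathcal J''\delta v,\delta v\rangle=0$. Since $\mathcal J''\ge0$, we get $\mathcal J''\delta v=0$ on $[-1,0]$ too. On that interval the variation of $p_v$ solves (1) and is annihilated by $\sigma^T$. By (A3), $\delta p(0)=0$. So $(\delta x,\delta p)\equiv0$, a contradiction.

*Step 4: smoothness.* As $y\to x$, forward optimal paths from $y$ converge to $\gamma$ on $[0,T]$, by weak compactness and uniqueness. They minimize $I+W(x(T))$, so they lift to Hamiltonian orbits ending on the graph of $-\nabla W$. Their endpoint is therefore $\pi^{-1}(y)$. So $W(y)$ equals $W(\pi^{-1}y)$ plus the cost of that orbit, which is smooth in $y$.

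Reversing time and using Lemma 2(a) gives the smoothness of $V$. ∎

Note that $\nabla V=-\nabla W$ and $Y=Z$ on $\mathcal K^\circ$.

## 3. Two estimates on the process

**Lemma 4.** *There is $N_0$ such that for fixed $0\le r_1<r_2<\infty$ and all $t\ge1$,*
$$\sup_{V(x)\le r_1}\mathbb P_x\Big(\sup_{[0,t]}V(X)\ge r_2\Big)\le t^{N_0}e^{-(r_2-r_1-o(1))/h},$$
*with $o(1)$ independent of $t$.*

*Proof.* The function $V$ is nonincreasing along the flow, hence constant on each minimal set. Suppose first that the compact band $\{r_1\le V\le r_2\}$ contains no minimal set. Then no orbit stays in it for longer than some fixed time. By weak compactness and additivity of the cost, there is an integer $T$ such that staying in the band for time $T$ costs at least $r_2-r_1$.

Suppose $X$ first reaches $\{V=r_2\}$ before time $t$. Then, in one of at most $t+1$ windows $[j,j+T+1]$, it starts in $\{V\le r_2\}$ and either stays in the band for time $T$ or crosses the band upwards. These trajectories form a closed set on which the cost is at least $r_2-r_1$.

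We apply the Freidlin–Wentzell upper bound, which is uniform over compact sets of initial points and does not require ellipticity [DZ, Cor. 5.6.15]. Each window has probability at most $e^{-(r_2-r_1-o(1))/h}$.

In general, remove from $[r_1,r_2]$ arbitrarily short intervals around the finitely many values of $V$ on minimal sets. Apply the strong Markov property to the remaining bands. ∎

Suppose $V+W\ge S_1$ on a set $E$, with $S_1<\infty$. Then $e^{-W/h}\le e^{-(S_1-V)_+/h}$ on $E$. Splitting according to the value of $\sup V(X)$ gives
$$\mathbb E_m\sup_{r\le t}\big(1_Ee^{-W/h}\big)(X_r)\le t^{N_0}e^{-(S_1-o(1))/h}.\tag{6}$$

Next we construct an approximate stationary density near $m$. We have
$$L^*(Ae^{-V/h})=e^{-V/h}\big[-(Y\cdot\nabla+F)A+h\,\partial_i\partial_j(a_{ij}A)\big].$$
The equation for $Q_m$ gives $F(m)=0$. Writing $Y_t$ for the flow of $Y$, set
$$A_0(x)=(\det Q_m)^{-1/2}\exp\Big(-\int_{-\infty}^0F(Y_tx)\,dt\Big).$$
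This is smooth, because $Y_t$ contracts exponentially with all its derivatives as $t\to-\infty$.

The next equations are $(Y\cdot\nabla+F)A_k=\partial_i\partial_j(a_{ij}A_{k-1})$. They are solved by integration along the same flow, provided the right side vanishes at $m$. To see that it does, let $\chi_0$ be a cutoff equal to $1$ near $m$, and apply Laplace's method to
$$\int L^*\Big(\chi_0\sum_{l<k}h^lA_le^{-V/h}\Big)dx=0 .$$
Borel summation and normalization give a probability density $\rho=(2\pi h)^{-n/2}\chi_0Ae^{-V/h}$, with $A\sim A_0+hA_1+\cdots$, such that
$$L^*\rho=O(h^\infty)\rho+r_h,\qquad \operatorname{supp}r_h\subset\operatorname{supp}\nabla\chi_0,\qquad \|r_h\|_{L^1}=O(e^{-c/h}).\tag{7}$$

**Lemma 5.** *There are $\eta>0$ and a neighbourhood $U$ of $m$ such that, for $x\in U$, $h^{-2}\le t\le e^{\eta/h}$ and bounded Lipschitz $g$,*
$$\Big|\mathbb E_xg(X_t)-\int g\rho\Big|\le O(h^\infty)\int|g|\rho+e^{-\eta/h}\big(\|g\|_\infty+\operatorname{Lip}g\big).$$

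*Proof.* Let $T=h^{-2}$. For small $r$, the set $\{V\le3r\}$ lies in a ball on which $\langle b(y)-b(y'),y-y'\rangle\le-c|y-y'|^2$, for a suitable scalar product.

Drive two solutions starting in $\{V\le2r\}$ by the same noise. By Itô's formula, $e^{ct}|X_t-X'_t|^2$ is a supermartingale until one of them leaves $\{V\le3r\}$. By Lemma 4, such an exit before time $T$ has exponentially small probability. So the oscillation of $P_Tg$ on $\{V\le2r\}$ is $O(e^{-c/h})(\|g\|_\infty+\operatorname{Lip}g)$.

Take $U=\{V\le r\}$ and $\eta$ small. Both $\rho$ and the law of $X_{t-T}$ give mass $1-O(e^{-c/h})$ to $\{V\le2r\}$. Hence $\mathbb E_xg(X_t)$ equals $\int P_Tg\,\rho$ up to the second error term.

For $0\le g\in C_c^\infty$, put $\varphi(t)=\int P_tg\,\rho$. The backward Kolmogorov equation and (7) give
$$|\varphi'|\le O(h^\infty)\varphi+O(e^{-c/h})\|g\|_\infty .$$
Gronwall's inequality on $[0,T]$ bounds $|\varphi(T)-\varphi(0)|$ by errors of the stated form. Approximation and the splitting $g=g_+-g_-$ finish the proof. ∎

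## 4. An approximate solution of $Lu=0$

Take the sets $\mathcal U_s$ disjoint from each other and from $\mathcal T$. In the open set where $W$ is positive and smooth, let $\mathcal O$ be the set of points whose forward $Z$-orbit stays in that set and reaches some $\mathcal U_s$. It is open. By Lemma 3, the open set
$$\Omega=\mathcal O\cup\bigcup_s\mathcal U_s\cup\mathcal B$$
contains $\mathcal K\setminus\{m\}$.

Let $\Phi$ be the standard normal distribution function. On $\mathcal U_s$,
$$L\,\Phi(\ell/\sqrt h)=h^{-1/2}\Phi'(\ell/\sqrt h)\,\big[b\cdot\nabla\ell-\ell\,\nabla\ell\cdot a\nabla\ell+h\,a:\nabla^2\ell\big].$$
Put $\ell\sim\ell_0+h\ell_1+\cdots$. The bracket vanishes at order zero by Lemma 2. At order $k$ we need $(Z_0\cdot\nabla-q)\ell_k=g_k$, where $g_k$ depends on earlier terms. A smooth solution is
$$\ell_k(x)=-\int_0^\infty e^{-\int_0^tq(x(r))\,dr}\,g_k(x(t))\,dt,$$
where $x(t)$ is the $Z_0$-orbit of $x$. Take a Borel sum $\ell$. Since $\Phi'(z)\le C(1+|z|)\Phi(z)$, the function $u_s=\Phi(\ell/\sqrt h)$ satisfies $Lu_s=O(h^\infty)u_s$.

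On compact subsets of $\{\ell_0<0\}$, the Gaussian tail expansion gives, with all derivatives,
$$u_s=\sqrt{h/2\pi}\;B\,e^{-W/h},\qquad B\sim\sum h^kB_k,\qquad B_0=e^{-\ell_0\ell_1}/|\ell_0| .\tag{8}$$
Since $Lu_s=O(h^\infty)u_s$, the coefficients satisfy
$$(Z\cdot\nabla-a:\nabla^2W)B_k=-a:\nabla^2B_{k-1},\qquad B_{-1}=0.\tag{9}$$
These linear equations extend the $B_k$ uniquely to $\mathcal O$, with $B_0>0$. A Borel sum in (8) then defines an approximate solution on $\mathcal O$. On $\mathcal B$ we use the exact solution $1$.

On overlaps, the ratios of these functions are $1+O(h^\infty)$ in $C^\infty_{\rm loc}$. Gluing them by a partition of unity gives a function $u$ on $\Omega$. It equals $u_s$ near $s$ and $1$ on $\mathcal T$. On compact subsets of $\Omega$, for small $h$,
$$u>0,\qquad Lu=O(h^\infty)\,u,\qquad u+h|\nabla u|\le Ce^{-W/h}.\tag{10}$$

The next lemma will bound the time spent in transit.

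**Lemma 6.** *Let $\mathcal K_1\subset\mathcal K\setminus\{m\}$ be compact. There is an $h$-independent $\Theta\in C^\infty(\Omega)$ such that $L(u\Theta)\ge c\sqrt h\,u$ outside $\mathcal T$, on a fixed neighbourhood of $\mathcal K_1$.*

*Proof.* Choose a smooth $g>0$ on $\mathcal O$ equal to $-q\ell_0$ near the gates, and put $\Theta=-\int_0^\infty g(Z_tx)\,dt$ on $\mathcal O$. Then $Z\cdot\nabla\Theta>0$. Near the gates $\Theta=\ell_0$, because $Z_0\cdot\nabla\ell_0=-q\ell_0$.

Extend $\Theta$ by $\ell_0$ across the gates. Then extend it to $\mathcal B$ so that $b\cdot\nabla\Theta>0$ on the finitely many branches in $\mathcal K$, outside the interior of $\mathcal T$. By (10),
$$u^{-1}L(u\Theta)=(b+2h\,a\nabla u/u)\cdot\nabla\Theta+O(h).$$
The vector field here converges locally uniformly to $Z$ on $\mathcal O$ and to $b$ on $\mathcal B$. This proves the claim away from the gates.

Near a gate, put $z=\ell/\sqrt h$. The right side equals
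$$q\sqrt h\,\big(z+2\Phi'(z)/\Phi(z)\big)+O(h).$$
Since $\Phi'(z)/\Phi(z)>\max(0,-z)$, the last bracket is continuous and exceeds $|z|$. It is therefore bounded below by a positive constant. ∎

## 5. Proof of Theorem 1(b) and (c)

Decrease $\eta$ in Lemma 5 so that $\eta<S/2$ and $\chi_0=1$ on $\{V\le\eta\}$. We may also assume that some positive definite quadratic form centred at $m$ has positive derivative along $Y$ on $\{0<V\le\eta\}$. Let $\Sigma\subset\{V<\eta/2\}$ be a small level set of this form. Each instanton crosses $\Sigma$ once, transversally.

Let $\mathcal K_1$ be the part of $\mathcal K$ on or outside $\Sigma$. Choose two smooth cutoffs with values in $[0,1]$:

- $\chi_1$ vanishes near the solid ellipsoid and equals $1$ near $\{V\ge\eta/2\}$;
- $\chi_2\in C_c^\infty(\Omega)$ equals $1$ near $\mathcal K_1$ and is supported in the neighbourhood given by Lemma 6.

Put $\chi=\chi_1\chi_2$ and $\mu(g)=\mathbb E_m\int_0^{t\wedge\tau}g(X_r)\,dr$. We write $\mathcal N$ for any term that is $O(h^\infty)\,t\,e^{-S/h}$ uniformly for $\frac12e^{\varepsilon/h}\le t\le e^{\varepsilon_0/h}$.

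*Step 1: commutators.* For $f\in\{1,\Theta\}$,
$$L(\chi uf)=\chi L(uf)+g_f+[L,\chi_2](\chi_1uf),\qquad g_f:=\chi_2[L,\chi_1](uf).$$
The last commutator is $O(e^{-W/h})$ and is supported in a fixed compact set disjoint from $\mathcal K$. There $V+W\ge S+c$. By (6), its $\mu$-integral is $\mathcal N$ if $\varepsilon_0$ is small.

The function $g_f$ is supported in $\mathcal O\cap\{V\le\eta/2\}$, where $W\ge S-\eta/2$. By (8), $|g_f|+h|\nabla g_f|\le Ce^{-W/h}$. Hence $\int|g_f|\rho\le Ch^{-n/2}e^{-S/h}$.

We now evaluate $\mu(g_f)$. Since $V\ge S$ on $\mathcal T$, Lemma 4 gives $\mathbb P_m(\tau\le t)\le e^{-\eta/h}$. So the stopping can be removed with error $\mathcal N$. By (6), times $r\le h^{-2}$ contribute at most $e^{-(S-o(1))/h}$, which is $\mathcal N$. Lemma 5 applies to later times. Thus
$$\mu(g_f)=t\int g_f\,\rho+\mathcal N .$$

*Step 2: Dynkin's formula.* Put
$$\tilde k=\int g_1\rho,\qquad \varphi(t)=\mathbb E_m(\chi u)(X_{t\wedge\tau}),\qquad R=\mu(\chi u).$$
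Recall that $\chi(m)=0$. Dynkin's formula for $f=1$, together with (10), gives
$$\varphi(t)=t\tilde k+O(h^\infty)R+\mathcal N .$$
For $f=\Theta$, together with Lemma 6, it gives
$$c\sqrt h\,R\le C\varphi(t)+Ch^{-n/2}\,t\,e^{-S/h}.$$
Combining the two yields
$$R\le Ch^{-(n+1)/2}\,t\,e^{-S/h},\qquad \varphi(t)=t\tilde k+\mathcal N .$$

*Step 3: the hitting probability.* On $\mathcal T$ we have $W=0$, and $\chi u=1$ except on a set where $V\ge S+c$. Therefore
$$\varphi(t)=\mathbb P_m(\tau\le t)+e(t)+\mathcal N,\qquad e(t):=\mathbb E_m[(\chi u)(X_t);\,t<\tau]\ge0 .$$
This gives $\mathbb P_m(\tau\le t)\le t\tilde k+\mathcal N$.

Since $\int_0^te(r)\,dr=R$, there is $t'\in[t-\sqrt t,t]$ with $e(t')\le R/\sqrt t=\mathcal N$. Then
$$\mathbb P_m(\tau\le t)\ge\mathbb P_m(\tau\le t')=t'\tilde k+\mathcal N=t\tilde k+\mathcal N .$$

*Step 4: the flux.* Define
$$J=\rho u\,b+h\big(\rho\,a\nabla u-u\operatorname{div}(a\rho)\big).$$
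Direct computation gives
$$\operatorname{div}J=\rho Lu-uL^*\rho,\qquad \rho\,[L,\chi_1]u=J\cdot\nabla\chi_1+h\operatorname{div}(\rho u\,a\nabla\chi_1).$$
Multiply the second identity by $\chi_2$, write $\nabla\chi_1=\nabla(\chi_1-1)$, and integrate by parts outside $\Sigma$. The terms containing $\nabla\chi_2$ are supported away from $\mathcal K$. The term containing $\operatorname{div}J$ is controlled by (7) and (10). With $\nu$ the outward normal,
$$\tilde k=k+O(h^\infty)e^{-S/h},\qquad k:=\int_\Sigma\chi_2\,J\cdot\nu\,d\Sigma .$$
By (8) and the form of $\rho$, this $k$ has the form (2), with
$$\beta_0=\chi_2A_0B_0\,(b+a\nabla V-a\nabla W)\cdot\nu .$$
On $\mathcal K\cap\Sigma$ this equals $A_0B_0\,\dot\gamma\cdot\nu>0$. Near $\mathcal K\cap\Sigma$, the coefficients $\beta_j$ do not depend on $\mathcal T$.

Near a point $x_0\in\mathcal K\cap\Sigma$ we have $S\le V+W\le S+C|x-x_0|^2$. This gives the two bounds in (c). The lower bound turns every error $\mathcal N$ into a relative error $O(h^\infty)$, which proves (b).

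If the coefficients are analytic near $\mathcal K$, so are the invariant manifolds and flows of Section 2. Hence $V+W$ is analytic near $\mathcal K\cap\Sigma$. Near a minimum of an analytic phase, a Laplace integral with smooth amplitude has an asymptotic expansion in rational powers of $h$ times integer powers of $\log h$ [AGV, Ch. 7]. By the lower bound, this expansion has a nonzero first term. This proves (c). ∎

## 6. Proof of Theorem 2

Let $\gamma$ be an instanton with $\gamma(0)\in\Sigma$. Put
$$G(t)=\nabla^2(V+W)(\gamma(t)),\qquad M(t)=DZ(\gamma(t)).$$
Then $G\ge0$, $G\dot\gamma=0$, $\ddot\gamma=M\dot\gamma$, and $M(t)\to M_s$ exponentially fast.

The two Hamilton–Jacobi equations show that $f=V+W$ satisfies $Z\cdot\nabla f+\nabla f\cdot a\nabla f=0$. Differentiate this twice on $\gamma$, where $\nabla f=0$:
$$\dot G=-GM-M^TG-2GaG .\tag{11}$$
Written as $\dot G=-G(M+aG)-(M+aG)^TG$, this shows that the rank of $G$ is constant.

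**(a)** Nondegenerate instantons correspond to nondegenerate minima of $(V+W)|_\Sigma$. These are isolated points of the compact set $\mathcal K\cap\Sigma$, so they are finite in number. Laplace's method in (2) gives the complete expansion.

Let $\det'G$ be the product of the nonzero eigenvalues of $G$. Then $\det(G|_{\nu^\perp})=\det'G\,(\dot\gamma\cdot\nu)^2/|\dot\gamma|^2$, so
$$2\pi c_\gamma=A_0B_0\,|\dot\gamma|/\sqrt{\det{}'G}\quad\text{at }t=0.\tag{12}$$

To evaluate this at $t=+\infty$, let $Q(t)>0$ solve
$$\dot Q=MQ+QM^T+2a,\qquad Q(0)=\big(G+\dot\gamma\dot\gamma^T\big)^{-1}\big|_{t=0}.$$
Since $M_s$ is stable, $Q(t)\to Q_s$.

For $r>0$, the matrix $Q+r\dot\gamma\dot\gamma^T$ solves the same linear equation, so its inverse solves (11). At $t=0$ this inverse tends to $G(0)$ as $r\to\infty$. Hence for all $t\ge0$,
$$G=\lim_{r\to\infty}(Q+r\dot\gamma\dot\gamma^T)^{-1}=Q^{-1}-\frac{Q^{-1}\dot\gamma\dot\gamma^TQ^{-1}}{\dot\gamma\cdot Q^{-1}\dot\gamma}.\tag{13}$$
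Define
$$\Lambda=\lim_{r\to\infty}r^{-1}\det(Q+r\dot\gamma\dot\gamma^T)=\det Q\;\dot\gamma\cdot Q^{-1}\dot\gamma .$$
By (13), the adjugate of $G$ is $\dot\gamma\dot\gamma^T/\Lambda$. Thus $\Lambda=|\dot\gamma|^2/\det'G$. Jacobi's formula and $\nabla V=-\nabla W$ give
$$\tfrac12\tfrac d{dt}\log\Lambda=\operatorname{tr}M+a:G=F-a:\nabla^2W .$$

Continue $A_0$ along $\gamma$ by its integral formula. By (9),
$$\tfrac d{dt}\log(A_0B_0)=-F+a:\nabla^2W .$$
So $A_0B_0\sqrt\Lambda$ is constant, and by (12) it equals $2\pi c_\gamma$.

As $t\to+\infty$ we have $Q\to Q_s$, $B_0|\ell_0|\to1$, and $\dot\gamma\cdot\nabla V=q\ell_0^2$ with $q\to\lambda$. This gives (3).

**(b)** Here $G\to H_*+\xi\xi^T$, which has rank at least $n-1$. So $\gamma$ is nondegenerate.

For any nondegenerate instanton and large $t$, put $\omega=\dot\gamma\cdot\nabla\ell_0/\sqrt\Lambda=q|\ell_0|/\sqrt\Lambda$. By (13), $G$ is bounded. Also $\det G=0$ and $\nabla^2W=\nabla\ell_0\nabla\ell_0^T+o(1)$. The formula for the adjugate and the constancy of $A_0B_0\sqrt\Lambda$ give
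$$\det\nabla^2V(\gamma(t))=-\omega^2+o(1),\qquad A_0(\gamma(t))\sim\frac{2\pi c_\gamma}\lambda\,\omega .\tag{14}$$
Under the hypothesis of (b), $\omega^2\to|\det H_*|$, and (4) follows.

**(c)** Under the eigenvalue condition, $-\lambda$ is a simple eigenvalue of $M_s$ with strictly largest real part. Since $M(t)\to M_s$ exponentially, $e^{\lambda t}\dot\gamma$ converges. Since $\frac d{dt}\ell_0=-q\ell_0$, the quantity $e^{\lambda t}\dot\gamma\cdot\nabla\ell_0$ has a nonzero limit. So $G$ converges by (13), and $\omega$ has a positive limit. By (14), $H_*$ is invertible.

Tangential arrival means $\dot\gamma\cdot\nabla\ell_0/|\dot\gamma|\to0$, that is, $\omega\to0$. The last claim then follows from (14). ∎

## 7. Proof of Theorem 3

By (A1), $P_t\Psi^l\le e^{-ct}\Psi^l+C$ for $l=1,2$. In particular $\|P_t\|\le C$.

Let $\nu_j$ be the Gaussian measure with mean $m_j$ and covariance $hQ_{m_j}$. Let $U_j\subset\mathcal T_j$ be small closed neighbourhoods as in Lemma 5. Let $0\le\zeta_j\le1$ be continuous, supported in $\mathcal T_j$, and equal to $1$ near $m_j$.

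*Step 1: local mixing.* We claim that
$$\|P_t(x,\cdot)-\nu_j\|_{TV}\to0\quad\text{uniformly for }x\in U_j,\ \ 2h^{-2}\le t\le e^{\eta/h}.\tag{15}$$
Use the variable $(x-m_j)/\sqrt h$. By Lemma 5, the law at time $t-1$ converges weakly to the invariant Gaussian law of the linearized equation. By Skorokhod's representation, it suffices to show the following: for convergent initial points, the rescaled solution $\mathsf X_h$ at time $1$ converges in total variation to the solution of the linearized equation.

The rescaled coefficients have uniformly bounded derivatives and converge locally to those of the linearized equation. By the standard estimates for stochastic equations [Nu, Ch. 2], $\mathsf X_h$ is bounded in every Malliavin space $\mathbb D^{2,p}$ and converges in law. Its Malliavin matrix converges in probability to a constant matrix, which is invertible by (A3).

Let $\vartheta_h$ be a smooth cutoff of the Malliavin matrix near that constant. Then $\mathbb E\vartheta_h\to1$, and Malliavin integration by parts gives $|\mathbb E[\vartheta_h\nabla f(\mathsf X_h)]|\le C\|f\|_\infty$. So the measures $\mathbb E[\vartheta_h;\mathsf X_h\in\cdot\,]$ are tight and have densities bounded in $BV$. They are therefore relatively compact in $L^1$. This proves (15).

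*Step 2: the projection.* Let $\theta$ be the hitting time of $\bigcup U_j$. Choose a compact set $\mathcal C$ outside which $L\Psi\le-1$. The mean time to reach $\mathcal C$ from $x$ is at most $\Psi(x)$.

Fix $\delta>0$. By (A3), the endpoints at time $1$ of paths from a given point with cost less than $\delta$ form a nonempty open set. This set meets a basin. By compactness, every point of $\mathcal C$ can be steered into the interior of $\bigcup U_j$ within a fixed time $T$ at cost less than $\delta$.

The large deviation lower bound [DZ, Cor. 5.6.15] gives $\mathbb P_x(\theta\le T)\ge e^{-2\delta/h}$ on $\mathcal C$. A failed attempt and the return to $\mathcal C$ take bounded mean time. Hence $\mathbb E_x\theta\le e^{o(1/h)}\Psi(x)$.

Choose $t_1=e^{o(1/h)}$ with $t_1\ge4h^{-2}$ and $\mathbb P_x(\theta>t_1/2)\le h\Psi(x)$. The strong Markov property and (15) give, for bounded $f$,
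$$P_{t_1}f=\sum_j\nu_j(f)\,P_{t_1}\zeta_j+o(1)\,\|f\|_\infty\Psi .$$
By Cauchy–Schwarz and the bound on $P_t\Psi^2$, the contribution of $\{X_{t_1}\notin\bigcup\mathcal T_j\}$ to $P_{t_1}\Psi$ is $o(1)\Psi$. So the approximation holds in operator norm. Moreover $P_{t_1}\zeta_j=\delta_{ij}+o(1)$ on $U_i$.

Thus $P_{t_1}$ is within $o(1)$ of a uniformly bounded projection $\Pi_0$ of rank $N$. Its Riesz projection $\Pi$ for the circle $|z-1|=1/2$ is $\Pi_0+o(1)$ and commutes with all $P_t$. Also $\|P_{t_1}(1-\Pi)\|=o(1)$, which gives $\|P_t(1-\Pi)\|\le Ce^{-t/t_1}$.

Evaluation at $m_1,\dots,m_N$ identifies the range of $\Pi$ with $\mathbb R^N$. In these coordinates $P_t=e^{tK}$ for a real matrix $K$. Its row sums vanish because $P_t1=1$.

*Step 3: the entries of $K$.* Put $t_0=h^{-2}t_1$ and $\mathsf A(t)_{ij}=(P_t\Pi\zeta_j)(m_i)$. Then $\mathsf A(t_0+t)=e^{tK}\mathsf A(t_0)$. For $t\ge t_0$,
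$$\mathsf A(t)_{ij}=\mathbb E_{m_i}\zeta_j(X_t)+O(e^{-1/h^2}).$$
For small $\varepsilon$ and $t_0\le t\le2e^{\varepsilon/h}$, Lemma 4 gives
$$\mathsf A(t)=1+O(e^{-c/h}),\qquad |\mathsf A(t)_{ij}|\le t^{N_0}e^{-(S_{ij}-o(1))/h}\quad(i\ne j).$$
For a direct pair and $e^{\varepsilon/h}\le t\le2e^{\varepsilon/h}$, we also have $\mathsf A(t)_{ij}=tk_{ij}(1+O(h^\infty))$. The upper bound is Theorem 1 with target $\mathcal T_j$. For the lower bound, use a much smaller target, from which the process stays in $\{\zeta_j=1\}$ with probability $1-O(e^{-c/h})$.

For $1\le t\le e^{\varepsilon/h}$, write $\mathsf A(t_0)=1+R_0$ and $\mathsf A(t_0+t)=1+R_1$. The matrix $e^{rK}$ stays close to $1$ for $0\le r\le t$, so
$$tK=\log\big[(1+R_1)(1+R_0)^{-1}\big].$$
Expand this in products of $R_0$ and $R_1$. Each term of the $(i,j)$ entry is a walk from $i$ to $j$. Erasing its loops leaves either the single step $i\to j$ or a chain of fewer than $N$ steps through another vertex. By the triangle inequality, such a chain has total cost at least
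$$S'_{ij}=\min_{l\ne i,j}(S_{il}+S_{lj})\ge S_{ij}.$$
Each erased step contributes $O(e^{-c/h})$. Summing the series,
$$tK_{ij}=(R_1)_{ij}\big(1+O(e^{-c/h})\big)+O\big(|(R_0)_{ij}|\big)+O\big(t^{NN_0}e^{-(S'_{ij}-o(1))/h}\big).$$
Taking $t=1$ gives the general bound in (b). For a direct pair, $\mathcal K$ contains no other sink, so $S'_{ij}>S_{ij}$. Taking $t=e^{\varepsilon/h}$ with $\varepsilon$ small then gives $K_{ij}=k_{ij}(1+O(h^\infty))$. This proves (b).

*Step 4: eigenvalues.* The matrix-forest identity states that, for any matrix with zero row sums,
$$\det(z-K)=\sum_{r=0}^{N-1}\hat f_r\,z^{N-r},$$
where $\hat f_r$ is the sum of $\prod K_{ij}$ over all forests with $r$ arrows. By (b), $\hat f_r=f_r(1+O(h^\infty))$ and $h\log\hat f_r\to-E_r$.

Near $z=-\hat f_r/\hat f_{r-1}$, the terms of indices $r-1$ and $r$ exceed all others by an exponential factor, by strict convexity of $E_r$. So for small $c>0$ the polynomial changes sign between the two points $-(\hat f_r/\hat f_{r-1})(1\pm e^{-c/h})$. This locates all $N-1$ nonzero roots and proves (c).

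*Step 5: transition times.* Apply Step 2 to the semigroup killed at $\tau$, acting on Borel functions with the same norm. Only the term $j=i$ survives, so the projection has rank one. Hence there are constants $g$ and $\kappa'\ge0$ with
$$\mathbb P_{m_i}(\tau>t)=g\,e^{-\kappa't}+O(e^{-t/t_1}).\tag{16}$$

Let $S_i=\min_{j\ne i}S_{ij}$ and $t=e^{\varepsilon/h}$ with $\varepsilon$ small. Lemma 4 gives $\mathbb P_{m_i}(\tau\le t_0)\le e^{-(S_i-o(1))/h}$. It also shows that hitting a non-minimizing target, or two different targets, before time $t_0+t$ has probability $O(e^{-(S_i+c)/h})$. So Theorem 1 gives
$$\mathbb P_{m_i}(\tau\le t_0+t)=t\kappa(1+O(h^\infty)).$$
Comparing (16) at $t_0$ and $t_0+t$ yields $\kappa'=\kappa(1+O(h^\infty))$ and $g=1+O(e^{-c/h})$. Integrating (16) gives the mean. The uniform estimate follows from (16) after time $t_0$ and from Lemma 4 before it. ∎

## 8. Proof of Theorem 4

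**(a)** Fix an instanton $\gamma$ with $\gamma(0)\in\Sigma$. Near $\Sigma$ use the coordinates $x=Y_r(y)$, $y\in\Sigma$. Put $\psi=|y-\gamma(0)|^2\psi_0(r)$, where $\psi_0\ge0$ is a narrow bump with $\psi_0(0)>0$. Let
$$\tilde b=b-\delta\psi\,a\nabla V .$$
For small $\delta>0$ this system is bistable, since a quadratic Lyapunov function near $m$ persists. It satisfies (A3), because its paths are paths of the original system with a modified control, and (1) changes only by a term linear in $\sigma^Tp$.

By (5), every path of the new system from $x$ to $x'$, with $V(x)<\infty$, satisfies
$$\tilde I\ge V(x')-V(x)+\delta\int\psi\,|\sigma^T\nabla V|^2dt .\tag{17}$$
The path $\gamma$ is unaffected, so $\tilde S=S$.

Along a new instanton the integral in (17) vanishes, so it is also an old instanton. By (A3), $\sigma^T\nabla V$ vanishes on no time interval along it. Hence $\psi=0$ along it, and it equals $\gamma$.

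Let $y\in\Sigma$ be near $\gamma(0)$. Near time $0$, the new backward optimal path to $y$ follows a smooth field that has $\gamma$ as an orbit. So $\psi\ge c|y-\gamma(0)|^2$ on it during a fixed short time. Applying (17) before and after $y$ gives
$$(\tilde V+\tilde W)(y)\ge S+c|y-\gamma(0)|^2 .$$
Thus $\gamma$ is nondegenerate for $\tilde b$.

**(b)** The local invariant manifolds of Lemma 2 depend continuously on the system in every $C^r$ topology. So $V_\epsilon\to V$ near $m$ and $W_{0,\epsilon}\to W_0$ near $s$.

Fix a large $T$ and transport the graph of $-\nabla W_{0,\epsilon}$ near $\gamma(T)$ backward for time $T$. By Step 3 of Lemma 3, this produces functions $\hat W_\epsilon\to W$ in $C^\infty$ near $\gamma(0)$. They are costs of actual paths to the saddle, so $W_\epsilon\le\hat W_\epsilon$. Hence $\limsup S_\epsilon\le S$.

Let $\gamma_\epsilon$ be instantons with $\gamma_\epsilon(0)\in\Sigma$. For $t\ge0$ they stay in a fixed compact set and avoid fixed neighbourhoods of both sinks. Any limit path $\gamma_*$ on $[0,\infty)$ therefore accumulates at $s$, and $V(\gamma_*(0))+I(\gamma_*)\le S$. By uniqueness, $\gamma_*=\gamma$. The costs converge, so the controls converge strongly in $L^2(0,\infty)$.

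The convergence $\gamma_\epsilon\to\gamma$ is then uniform on $[0,\infty)$. Otherwise, after entering a small ball around $s$, $\gamma_\epsilon$ would leave it again at times tending to infinity. The shifted paths would converge to an unstable branch and so approach a sink, which is impossible.

The Hamiltonian lift of $\gamma_\epsilon$ thus lies on the graph of $-\nabla W_{0,\epsilon}$ for $t\ge T$. By Step 4 of Lemma 3, $W_\epsilon=\hat W_\epsilon$ near $\gamma_\epsilon(0)$. So $\gamma_\epsilon(0)$ is a critical point of $(V_\epsilon+\hat W_\epsilon)|_\Sigma$ close to $\gamma(0)$. By the implicit function theorem, there is only one such point, and it is nondegenerate. ∎

**An open set where (4) is undefined.** Take $\sigma=\mathrm{Id}$ on $\mathbb R^2$ and
$$b(x,y)=(-U'(x),\,-\alpha y+g(x)).$$
Here $U$ is a Morse double well, quadratic at infinity, with maximum $x_s$, and $0<\alpha<\lambda=-U''(x_s)$. The function $g\ge0$ is a nonzero bump supported strictly between the starting minimum and $x_s$.

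The only instanton solves $\dot x=U'(x)$, $\dot y=-\alpha y+g(x)$. It is nondegenerate, because $V+W=S+\alpha y^2/2$ near its initial part. For large $t$ we have $y=ce^{-\alpha t}$ with $c>0$, while $x-x_s=O(e^{-\lambda t})$. So it arrives tangentially.

This instanton is not on the strong stable manifold of $Z_0$. By the proof of (b), that remains true under small perturbations. The hypothesis behind (4) is therefore not generic.

## 9. Kinetic models out of equilibrium

Consider on $\mathbb R^l\times\mathbb R^l$
$$dz=y\,dt,\qquad dy=\big(-\nabla U(z)+g(z)-\Gamma y\big)dt+\sqrt{2h\Gamma T}\,dw ,$$
with $\Gamma\ge0$ and $T>0$ diagonal matrices. Let $U$ be a Morse function whose critical points are two minima and one point of index one. Assume that $g$ and $\nabla U-U_\infty z$ are bounded with all their derivatives, for some positive definite matrix $U_\infty$. We consider two cases.

- **Kramers–Fokker–Planck:** $\Gamma>0$, and the force $g$ need not be a gradient.
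- **Chain between two baths:** $g=0$, and only $\Gamma_1$ and $\Gamma_l$ are nonzero. The matrices $\nabla^2U$ and $U_\infty$ are tridiagonal, and their entries next to the diagonal never vanish.

**Corollary 5.** *Theorems 1 and 3 give the transition times and the spectral gap, up to factors $1+O(h^\infty)$, for the chain at any two temperatures. They do so for the Kramers–Fokker–Planck model whenever it is bistable, in particular for small $g$. If $T$ is close to the identity and $g$ is small in $C_b^\infty$, both rates have the complete expansions of Theorem 2(a), each with a single instanton.*

*Proof.* Write $p=(p^z,p^y)$. Equation (1) reads
$$\dot p^z=(\nabla^2U-Dg^T)p^y,\qquad \dot p^y=-p^z+\Gamma p^y .$$
If $\Gamma>0$, then $\sigma^Tp\equiv0$ gives $p^y=0$ and then $p^z=0$. For the chain, $p^y_1=0$ gives $p^z_1=0$, then $p^y_2=0$, and so on along the chain. This proves (A3).

For $g=0$, the energy $E=|y|^2/2+U$ satisfies $\dot E=-y\cdot\Gamma y$. The same induction shows that $E$ is constant only along equilibria, and that the linearizations have no imaginary eigenvalues. Deforming $\Gamma$ to the identity shows that the number of unstable eigenvalues equals the Morse index. Likewise the linear drift defined by $U_\infty$ is stable, so (A1) holds with a quadratic $\Psi$.

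The two unstable branches converge to different sinks. Otherwise one basin together with the stable manifold of the saddle would be open and closed. So the system is bistable. This persists for small $g$, because minimal sets of the perturbed flow stay near the three hyperbolic equilibria.

For $g=0$, the reversal $(z(-t),-y(-t))$ of either branch is a path of finite cost. For $\Gamma>0$, every smooth curve $z(t)$ defines a path. In both cases $S_{12}$ and $S_{21}$ are finite.

Finally let $T=1$ and $g=0$. Then $H(x,\nabla E)=0$. By (5), the reversed branch is the only instanton, and $V=E-E(m)$ near it. It is nondegenerate by Theorem 2(b), and Theorem 4(b) concludes the proof. ∎

In this last case $F=0$, and (4) reduces to the classical Kramers constant found in [HHS1].
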